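\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\wU}{\widehat{U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Duflo's conjecture for Riemannian homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a Lie group, and let $K$ be a compact subgroup of $G$. A conjecture of Duflo predicts that the center of the algebra of invariant differential operators on $G/K$ is isomorphic to the Poisson center of the algebra of their symbols. We prove the conjecture for every such pair, and also for operators on homogeneous line bundles when the action is effective. In particular, if $(G,K)$ is a Gelfand pair, then the eigenvalues of a spherical function are exactly the values of the invariant polynomials on a closed complex $K$-orbit. The isomorphism was previously known for $G$ reductive and for compact extensions of Heisenberg groups. For general Gelfand pairs it was known only after localization.
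\end{abstract}

\section{Introduction}\label{Introduction}

A \emph{Riemannian homogeneous space} is a quotient $G/K$ of a Lie group by a compact subgroup. Let $\g\supset\kk$ be the complexified Lie algebras. The invariant differential operators on $G/K$ form the algebra
\[
\D=\big(U(\g)/U(\g)\kk\big)^K,
\]
and their symbols form the Poisson algebra $\mc P=\C[\kk^\perp]^K$, where $\kk^\perp\subset\g^*$. We write $Z(\D)$ for the center of $\D$ and $Z(\mc P)$ for the Poisson center of $\mc P$. When $K$ is trivial, the two are related by a classical theorem.

\begin{theorem}\cite{Du77}
For every finite-dimensional Lie algebra $\g$, the center of $U(\g)$ is isomorphic to $\C[\g^*]^{\g}$.
\end{theorem}

Duflo conjectured in \cite{Du86} that this extends to all homogeneous spaces, and to operators twisted by a character. For a $K$-invariant $\chi\in\kk^*$, the twisted algebras are
\[
\D_\chi=\Big(U(\g)\Big/\sum_{X\in\kk}U(\g)(X-\chi(X))\Big)^K,\qquad \mc P_\chi=\C[\chi+\kk^\perp]^K,
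\]
and the conjecture asserts that $Z(\D_\chi)\cong Z(\mc P_\chi)$. (The half-density correction in the general statement vanishes for compact $K$.)

Knop \cite{Kn} established the isomorphism $Z(\D)\cong Z(\mc P)$ for reductive $G$. Symmetric pairs and nilpotent groups have been studied in \cite{Rou,CT} and \cite{CG}. The work closest to ours is that of Rybnikov \cite{Ry}. For a class of Riemannian homogeneous spaces containing all Gelfand pairs, he shows that certain \emph{localizations} of the two centers are isomorphic. He removes the localization for the spaces $(K\ltimes N)/K$ with $N$ a Heisenberg group. To our knowledge, the conjecture itself has remained open even for Gelfand pairs.

Our main result is the following.

\begin{theorem}\label{MainThm}
Let $K$ be a compact subgroup of a Lie group $G$.
\begin{enumerate}
\item There is an algebra isomorphism $\gamma:Z(\mc P)\to Z(\D)$ such that $\gamma(c)$ has principal symbol $c$ whenever $c$ is homogeneous.
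\item Suppose that $\kk$ contains no nonzero central element of $\g$, as is the case when $G$ acts effectively. Then for every $K$-invariant $\chi\in\kk^*$,
\[
Z(\D_\chi)\cong Z(\mc P)\cong Z(\mc P_\chi).
\]
\end{enumerate}
\end{theorem}

We make no claim about noncompact isotropy groups. If $(G,K)$ is a Gelfand pair, then $\D$ is commutative and the bracket on $\mc P$ vanishes. Characters of $\mc P$ correspond to closed $K_\C$-orbits, so we obtain the following statement. Here $\widehat D(\phi)$ is the eigenvalue of $D$ on a spherical function $\phi$.

\begin{corollary}
For every Gelfand pair $(G,K)$, the algebras $\D$ and $\mc P$ are isomorphic. Each spherical function $\phi$ determines a unique closed orbit $K_\C\cdot\ell_\phi\subset\kk^\perp$ such that $\widehat{\gamma(p)}(\phi)=p(\ell_\phi)$ for all $p\in\mc P$.
\end{corollary}

Our starting point is the argument by which Friedlander, Grodzicki, Johnson, Ratcliff, Romanov, Strasser and Wessel \cite{FGJ}, building on \cite{BR}, construct an orbit model for the spectra of certain nilpotent Gelfand pairs. They let an invariant operator act on highest weight vectors for a stabilizer. The top-order term of the result is a value of its symbol, and no information is lost because invariant polynomials separate orbits. In \cite{FGJ} the lower-order terms are discarded in a limit. We use the same comparison, with highest weights for a maximal torus of the principal isotropy group, but we keep every order. This reduces Theorem \ref{MainThm} to pairs with finite principal isotropy. For those, Kontsevich's local form of the Duflo map produces central elements with rational coefficients, and the remaining task is to rule out poles.

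The paper is arranged as follows. Section \ref{Casimir} collects facts on Casimir functions and star products. Section \ref{Finite} treats finite principal isotropy. Section \ref{Highest} studies the action of invariant operators on highest weight vectors. We prove Theorem \ref{MainThm} in Section \ref{Iso}, and Section \ref{Example} illustrates the construction.

\renewcommand\thesubsection{\arabic{subsection}}
\subsection{Preliminaries and Notation}
\begin{itemize}
\item We use only the \emph{pair} $(\g,K)$, that is, a real Lie algebra with an action of a compact group $K$ extending the adjoint action of the subalgebra $\mathrm{Lie}\,K$. Fraktur letters denote complexifications. Dividing by the largest ideal of $\g$ contained in $\kk$ changes neither $\D$ nor $\mc P$. We therefore assume throughout that $\kk$ contains no nonzero central element. The Killing form of $\g$ is then negative definite on $\mathrm{Lie}\,K$.
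\item We fix a real $K$-stable complement $\p$ to $\kk$ and identify $\p^*=\kk^\perp$. The coadjoint action is written $X\ell$, and $\kk_\ell$, $\g_\ell$ are the stabilizers of $\ell$.
\item A real point $\ell\in\p^*$ is \emph{principal} if its orbit is of principal type. If $M$ is its stabilizer, then $\p^*=\kk\ell+(\p^*)^M$, and the differentials at $\ell$ of the elements of $\mc P$ span the annihilator of $\kk\ell$ in $\p$.
\item $U_\hbar(\g)$ is the graded algebra with relations $XY-YX=\hbar[X,Y]$, where $X$ and $\hbar$ have degree one. We let $Q_\chi$ be its quotient by the left ideal generated by the elements $X-\hbar\chi(X)$, $X\in\kk$, and we denote the generator of this module by $\mathbf 1$. The algebra $\D_{\hbar,\chi}=Q_\chi^K$ specializes to $\D_\chi$ at $\hbar=1$ and to $\mc P$ at $\hbar=0$.
\item Functions are analytic and complex valued. Local statements about series in $\hbar$ are understood order by order, so a neighborhood may depend on the order.
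\end{itemize}

\section{Casimir Functions and Star Products}\label{Casimir}

A \emph{Casimir function} on an open subset of a Poisson manifold $(\mc M,\pi)$ is a function with zero Hamiltonian vector field. A \emph{Poisson transversal} is a submanifold that meets the symplectic leaves transversally and symplectically.

\begin{theorem}\label{split}\cite{We,FM}
Near a point of a Poisson transversal $\mc N$, the manifold $\mc M$ is the product of $\mc N$ and a symplectic vector space $V$. If a compact group of automorphisms fixes the point and preserves $\mc N$, the splitting can be chosen equivariant, with a linear action on $V$.
\end{theorem}

The proof uses only flows and averaging, so it gives an analytic splitting for analytic data. It follows that restriction to $\mc N$ is a bijection on germs of Casimir functions, and also on formal ones.

\begin{lemma}\label{extend}
Let $\mc C\subset\mc M$ be transverse to the symplectic leaves, and let $c$ be a function on $\mc C$. If $dc$ vanishes on $T\mc C\cap\operatorname{im}\pi^\sharp$ at the points of a dense subset, then $c$ extends uniquely to a Casimir function near $\mc C$.
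\end{lemma}

\begin{proof}
By transversality the covectors $\alpha$ with $\pi^\sharp\alpha\in T\mc C$ form a vector bundle, so the hypothesis holds at every point. Near a point of $\mc C$, write $\mc M=V\times\mc N$ with $V$ the leaf through that point. The projection $\mc C\to\mc N$ is a submersion whose fibers lie in leaves. Hence $c$ comes from a function on $\mc N$. Every Hamiltonian vector on $\mc N$ lifts to $T\mc C\cap\operatorname{im}\pi^\sharp$, so this function is a Casimir function. Uniqueness is clear, and the local extensions patch.
\end{proof}

\begin{lemma}\label{criterion}
A polynomial $c\in\mc P$ lies in $Z(\mc P)$ if and only if $dc_\ell$ vanishes on $\g\ell\cap\p^*$ for all $\ell$ in some nonempty open set of real points. In that case the same holds at every $\ell\in\p^*$ where $\dim\kk_\ell$ is minimal.
\end{lemma}

\begin{proof}
We have $X\ell\in\p^*$ exactly when $X$ annihilates $\kk\ell$. At a principal point this means that $X\equiv df_\ell$ modulo $\kk$ for some $f\in\mc P$, and then $dc(X\ell)=\pm\{c,f\}(\ell)$. The annihilators of $\kk\ell$ form an algebraic vector bundle over the set where $\dim\kk_\ell$ is minimal. Both assertions follow by Zariski density.
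\end{proof}

Let $\pi$ be a Poisson structure on an open subset of a vector space. Kontsevich \cite{Ko} attaches to it a star product $\star_\pi$ and a series of differential operators $I_\pi=\mathrm{id}+O(\hbar)$, the tangent map of his formality morphism. Both are sums over graphs in the upper half plane. Each vertex carrying $\pi$ emits two edges, and the weight of a graph is the integral of the product of the angle forms of its edges. The formulas are equivariant under affine changes of coordinates. We normalize them so that $[f,f']_\star=\hbar\{f,f'\}+O(\hbar^2)$.

\begin{theorem}\label{Kont}\cite[\S 8]{Ko}, \cite{MT}
\begin{enumerate}
\item If $c,c'$ are Casimir functions on an open subset, then $I_\pi(c)$ is central there, and $I_\pi(cc')=I_\pi(c)\star_\pi I_\pi(c')$.
\item If the coefficients of $\pi$ are affine, then $[x,f]_\star=\hbar\{x,f\}$ for every linear function $x$.
\item For the linear Poisson structure on $\g^*$, the polynomials form the algebra $U_\hbar(\g)$, and $I_\pi$ is the Duflo map on invariant polynomials.
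\end{enumerate}
\end{theorem}

We will need to change coordinates nonlinearly. The next lemma is a formal consequence of Kontsevich's construction.

\begin{lemma}\label{natural}
Let $\phi$ be a germ of a change of coordinates, and put $\pi'=\phi^*\pi$. There is a series of differential operators $E=\phi^*\circ(\mathrm{id}+O(\hbar))$ that takes $\star_\pi$ to $\star_{\pi'}$ and satisfies $E(I_\pi(c))=I_{\pi'}(\phi^*c)$ for every Casimir function $c$ on any open subset.
\end{lemma}

\begin{proof}
By affine equivariance we may assume that $\phi$ fixes $0$ and is tangent to the identity. Let $\xi_s$ be the vector field generating the path $\phi_s(x)=\phi(sx)/s$. Put $\pi_s=\phi_s^*\pi$ and $c_s=\phi_s^*c$. Let $\mc U_j$ be the components of the formality morphism twisted by $\hbar\pi_s$, and set $D_s=\mc U_1(\xi_s)=\xi_s+O(\hbar)$.

The first $L_\infty$ relation gives $\partial_s\star_{\pi_s}=[D_s,\star_{\pi_s}]$. Apply the second relation to $(\xi_s,c_s)$. The term $\mc U_2(\xi_s,c_s)$ vanishes because it has degree $-2$, and $[\pi_s,c_s]=0$. What remains is $\partial_sI_{\pi_s}(c_s)=D_sI_{\pi_s}(c_s)$. Now solve $\partial_sE_s=D_sE_s$ with $E_0=\mathrm{id}$, order by order, and take $E=E_1$.
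\end{proof}

\begin{lemma}\label{special}
\begin{enumerate}
\item Suppose that the coordinates split as $(x,y)$, where $\{x_i,y_j\}=0$ and the brackets $\{x_i,x_j\}$ depend only on $x$. On functions of $x$, the operators $\star_\pi$ and $I_\pi$ agree with those of the Poisson structure in the variables $x$.
\item Suppose that the coordinates split as $(x,z)$, where $\{x_i,z_j\}=O(|z|)$ and $\{z_i,z_j\}=O(|z|^2)$. In polar coordinates $z=r\hat z$, the bracket and all the operators in $\star_\pi$ and $I_\pi$ extend analytically across $r=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\pi=\pi_x+\pi_y$. An edge leaving a vertex that carries $\pi_y$ differentiates in $y$, so it must end at another such vertex. Suppose that there are $n\geq1$ of these vertices. Their $2n$ angle forms are pulled back from the configuration space of $n$ points modulo real affine maps, which has dimension $2n-2$. The weight is therefore zero.

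(2) The pullback of $\pi$ under $z\mapsto\epsilon z$ is analytic at $\epsilon=0$. By equivariance, the same is true of our operators. Hence the coefficient of a term with $j$ derivatives in $z$, counted over all arguments, vanishes to order $j$ at $z=0$. Since the vector fields $r\partial_{z_i}$ are analytic in polar coordinates, the claim follows.
\end{proof}

\section{Pairs with Finite Principal Isotropy}\label{Finite}

In this section we assume that the Zariski open set
\[
\Omega=\{\ell\in\p^*:\kk_\ell=0\}
\]
is nonempty. Let $\mc U$ be the sheaf of series in $\hbar$ on $\g^*$, with Kontsevich's product, and write $I=I_\pi$. Let $\mc J$ be the left ideal generated by the elements $X-\hbar\chi(X)$, $X\in\kk$, and put $\mc Q=\mc U/\mc J$. By repeated division, every section of $\mc Q$ has a unique representative that depends only on the coordinates in $\p$. This identifies $\mc Q$, $K$-equivariantly, with the sheaf of series on $\p^*$, and the polynomial sections form $Q_\chi$. Each coefficient of $f\cdot\mathbf 1$ is a combination, with polynomial coefficients, of finitely many derivatives of $f$ along $\p^*$.

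The annihilator of $\g\ell+\p^*$ is $\kk_\ell$, so $\Omega$ is transverse to the symplectic leaves of $\g^*$. By Lemmas \ref{extend} and \ref{criterion}, every $c\in Z(\mc P)$ extends uniquely to a Casimir function $\tilde c$ near $\Omega$.

\begin{definition}
For $c\in Z(\mc P)$, the \textbf{local Duflo element} is the section
\[
\Gamma_\chi(c)=I(\tilde c)\cdot\mathbf 1=\sum_{k\geq0}\hbar^k\Gamma_k
\]
of $\mc Q$ over $\Omega$.
\end{definition}

The derivatives of $\tilde c$ along $\Omega$ are found from those of $c$ by solving the linear equations $X\tilde c=0$, $X\in\g$, and their derivatives. By transversality, the $\Gamma_k$ are rational functions that are regular on $\Omega$. Uniqueness of $\tilde c$ shows that they are $K$-invariant. If $c$ is homogeneous, then $\Gamma_k$ is homogeneous of degree $\deg c-k$.

\begin{theorem}\label{finite}
The functions $\Gamma_k$ are polynomials. Consequently $\Gamma_\chi$ is a graded algebra homomorphism from $Z(\mc P)$ to the center of $\D_{\hbar,\chi}$, and $\Gamma_\chi(c)\equiv c$ modulo $\hbar$.
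\end{theorem}

The second sentence follows from the first and Theorem \ref{Kont}(1). For the first, it is enough to exclude poles along hypersurfaces outside $\Omega$, and we may assume that $K$ is connected. Such hypersurfaces do occur, but they are all of one kind.

\begin{lemma}\label{wall}
Let $\mc E\subset\p^*\setminus\Omega$ be an irreducible hypersurface. Then $\mc E$ contains a real point $\ell_1$ whose stabilizer has identity component $H\cong\SU_2$. The real normal space to $K\ell_1$ in $\p^*$ is the sum of $\HH$, with $H$ acting by left multiplication, and a trivial representation.
\end{lemma}

\begin{proof}
The hypersurface $\mc E$ is $K_\C$-stable. Choose a closed orbit in it whose stabilizer $S$ is minimal. By \cite[\S5]{Sch}, we may take $S$ to be the complexification of a subgroup of $K$. The slice representation is then defined over $\R$. Write it as $N_0\oplus N_1$, where $N_0$ is the fixed part, and let $|z|^2$ be an invariant positive form on $N_1$.

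By Luna's slice theorem \cite{Lu}, the complement of $\Omega$ corresponds to $N_0\times Y$, where $Y$ is the cone of points of $N_1$ with infinite stabilizer. So $\mc E$ corresponds to $N_0\times\mc E_1$, where $\mc E_1$ is a union of components of $Y$ of codimension one. By minimality, $\mc E_1$ contains no nonzero closed orbit. Thus every homogeneous invariant of positive degree vanishes on $\mc E_1$.

If $\dim N_1\leq2$, then $S^0$ is trivial or acts on a plane by rotations, and $Y$ contains no hypersurface. Hence $\dim N_1\geq3$, and $|z|^2$ is irreducible. It therefore defines $\mc E_1$, divides every homogeneous invariant of positive degree, and generates the invariants. Since invariants separate the orbits of a compact group, the compact form $H$ of $S^0$ is transitive on the real unit sphere of $N_1$. The stabilizers are finite and the sphere is simply connected, so $H$ is diffeomorphic to it. This forces $H=\SU_2$, acting on $\HH$.

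Finally, $\mc E$ contains an open subset of $(\p^*)^S$, and hence all of it. Take for $\ell_1$ a generic real point of $(\p^*)^S$.
\end{proof}

Fix $\mc E$, $\ell_1$ and $H$ as in the lemma, and regard the real form of $\g^*$ as an analytic Poisson manifold $\mc M$. Let $\mc C\subset\mc M$ be the real form of $\p^*$.

\begin{lemma}\label{normal}
Near $\ell_1$ there is an $H$-equivariant splitting $\mc M=\R^{2s}\times\mc M'$, with canonical coordinates $(q,p)$ on $\R^{2s}$ and coordinates
\[
(\mu,z,y)\in\mf{su}_2^*\times\HH\times\R^e
\]
on $\mc M'$, with the following properties. The group $H$ acts linearly on $\mc M'$, fixes $y$, and has moment map $\mu$. Moreover $\mc C=\{p=0,\ \mu=0\}$, and the $K$-invariant functions on $\mc C$ are functions of $(|z|^2,y)$.
\end{lemma}

\begin{proof}
Let $\mf r$ be an $H$-stable complement to $\mathrm{Lie}\,H$ in $\mathrm{Lie}\,K$. Split $\mc M=V\times\mc N$ equivariantly, with $V$ the leaf through $\ell_1$. The subspace $\mf r\ell_1\subset V$ is isotropic, so it has an $H$-stable coisotropic complement $\Lambda$. Define $q:\mc M\to\mf r$ by requiring that $\xi\in\exp(q(\xi))\cdot(\Lambda\times\mc N)$. The fibers of $q$ are coisotropic, so $\{q_i,q_j\}=0$.

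Put $\theta_i(q)=(\partial_i\exp q)\exp(-q)\in\kk$ and $p_i(\xi)=\langle\xi,\theta_i(q(\xi))\rangle$. Then $\{p_i,q_j\}=-\delta_{ij}$. The Maurer--Cartan equation $\partial_i\theta_j-\partial_j\theta_i=[\theta_i,\theta_j]$ gives $\{p_i,p_j\}=0$. The Hamiltonian flows of $q$ and $p$ split off $\R^{2s}$ equivariantly, with $\mc M'=\{q=p=0\}$. The functions $p_i$ vanish on $\mc C$, and their flows move $\mc C$ along $K$-orbits.

Let $\mu$ be the restriction to $\mc M'$ of the moment map of $H$. It is a submersion, and $\mc C\cap\mc M'=\{\mu=0\}$ is a slice for $K$. By averaging we complete $\mu$ to coordinates in which $H$ acts linearly.
\end{proof}

By Lemma \ref{natural}, we may compute in these coordinates. Near $\ell_1$, each $\Gamma_k$ is an analytic function of $(|z|^2,y)$ divided by a power of $|z|^2$, and $\mc E$ is defined by $|z|^2=0$. So $\Gamma_k$ has no pole along $\mc E$ as soon as it is bounded at the real points near $\ell_1$.

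For $a\in\HH$ let $z_a=\langle a,z\rangle$. The element $-1\in H$ negates $z$ and fixes $\mu$ and $y$. Hence
\begin{equation}\label{beta}
\{z_a,y_j\}=O(|z|),\qquad \{z_a,z_b\}=\beta(\mu,y)(a,b)+O(|z|^2),
\end{equation}
where $\beta$ is an equivariant function with values in the real skew forms on $\HH$. A nonzero $H$-invariant real skew form on $\HH$ is nondegenerate. If $\beta(0,y)\neq0$ for some small $y$, we move $\ell_1$ to that point. We are thus left with two cases: either $\beta(0,0)$ is nondegenerate, or $\beta(0,y)$ vanishes identically.

\begin{lemma}\label{caseA}
If $\beta(0,0)$ is nondegenerate, then no $\Gamma_k$ has a pole along $\mc E$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{split} to the transversal $\{z=0\}$, so that $\mc M'=\HH\times\mc N$ with $\HH$ symplectic. Then $\mu=\mu_\HH+\nu$, where $\mu_\HH$ is quadratic in $z$ and $\nu$ is the moment map of $\mc N$. Choose coordinates $(\nu,y)$ on $\mc N$ with $y$ invariant, so that $\{\nu,y\}=0$. By Lemma \ref{special}(1) and Theorem \ref{Kont}, the coordinates $(q,p,z,\nu)$ generate the tensor product of a Weyl algebra and $U_\hbar(\mf{sl}_2)$. Let $\hat\mu=\hat\mu_\HH+\nu$, with $\hat\mu_\HH$ in symmetric ordering, and let $\mc J'$ be the left ideal generated by $p$ and $\hat\mu$.

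We first claim that $\mc U/\mc J\cong\mc U/\mc J'$ as $\mc U$-modules near $\ell_1$. Both modules are free of $\hbar$-torsion and reduce to the functions on $\mc C$. The generators $g_i$ of $\mc J'$ span the Lie algebra $\mf a=\C^s\times\mf{sl}_2$ under $\hbar^{-1}[\cdot,\cdot]$. Suppose that $\mc J$ contains elements $g_i+\hbar^k\phi_i$ with $k\geq1$. Since $\mc J$ is closed under $\hbar^{-1}[\cdot,\cdot]$, the leading terms of the $\phi_i$ restrict to a $1$-cocycle of $\mf a$ in the functions on $\mc C$. This cocycle is the coboundary of a function $-f$, by the Poincar\'e lemma in $q$ and averaging over the simply connected group $H$. After conjugation by $\exp(\hbar^{k-1}f)$, the ideal $\mc J$ contains elements $g_i+O(\hbar^{k+1})$. Repeating this, we conjugate $\mc J$ to $\mc J'$, which proves the claim. Module isomorphisms commute with central elements on every open subset. It therefore suffices to show that $I(\tilde c)\cdot\mathbf 1$ is analytic at $\ell_1$ in $\mc U/\mc J'$.

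Identify $\HH\otimes\C$ with $T^*\C^2$, with coordinates $(x,\xi)$, and let $u=x_1\xi_1+x_2\xi_2$. This is a nonzero multiple of $|z|^2$. Let $C=h^2+4ef$ be the quadratic invariant of $\mf{sl}_2$, so that $C(\mu_\HH)=u^2$. The Duflo image of $C$ is
\[
\widehat C=h^2+2ef+2fe+\hbar^2.
\]
It acts on polynomials of degree $m$ in $x$ by $\hbar^2(m+1)^2$. Thus $\widehat C(\hat\mu_\HH)=\hat u^2$, where $\hat u$ is $u$ in symmetric ordering. By Lemma \ref{special}(1) we have $I(C(\nu))=\widehat C(\nu)$. Since $\nu\cdot\mathbf 1=-\hat\mu_\HH\cdot\mathbf 1$ and $\nu$ commutes with $\hat\mu_\HH$,
\[
I(C(\nu))\cdot\mathbf 1=\hat u^2\cdot\mathbf 1.
\]

Near the points of $\mc C$ with $u\neq0$, let $t$ be the square root of $C(\nu)$ that equals $u$ on $\mc C$. It is a Casimir function. The action of $I(t)$ and right multiplication by $\hat u$ are commuting endomorphisms of $\mc U/\mc J'$ with the same square. Their sum is injective, because it reduces to multiplication by $2u$. Hence they are equal.

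Finally, write $c=F_0(u^2,y)+uF_1(u^2,y)$ with $F_0,F_1$ analytic. The brackets $\{y_i,y_j\}$ are invariant, so they are functions of $(C(\nu),y)$. The equations $\sum_j\{y_i,y_j\}(u^2,y)\,\partial c/\partial y_j=0$ therefore hold separately for the even and odd parts of $c$ in $u$. Thus $\widetilde F_i=F_i(C(\nu),y)$ are Casimir functions on a full neighborhood of $\ell_1$, and $\tilde c=\widetilde F_0+t\widetilde F_1$. By Theorem \ref{Kont}(1),
\[
I(\tilde c)\cdot\mathbf 1=\big(I(\widetilde F_0)+I(\widetilde F_1)\star\hat u\big)\cdot\mathbf 1,
\]
and this is analytic at $\ell_1$.
\end{proof}

\begin{lemma}\label{caseB}
If $\beta(0,y)$ vanishes identically, then no $\Gamma_k$ has a pole along $\mc E$.
\end{lemma}

\begin{proof}
We first show that $\beta=0$. The computation is the one that governs infinitesimal Hecke algebras \cite{EGG}. Suppose that $\beta$ vanishes to finite order $n\geq1$ in $\mu$, and fix $y$ for which the part $\beta_n$ of degree $n$ is nonzero. In the Jacobi identity for $z_a,z_b,z_d$, take the terms that are linear in $z$ and of degree $n-1$ in $\mu$. By \eqref{beta}, they all come from brackets of $\mu$ with $z$. Identifying $\mf{su}_2$ with $\operatorname{Im}\HH$, we get
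\begin{equation}\label{jacobi}
\sum_{\mathrm{cyclic}}\big(\nabla_\mu\beta_n(a,b)\big)\,d=0\qquad(a,b,d\in\HH).
\end{equation}
If $n$ is even, equivariance gives $\beta_n=|\mu|^n\omega$ for a nonzero invariant form $\omega$. Then \eqref{jacobi} says that $\sum_{\mathrm{cyclic}}\omega(a,b)d=0$, which is false for a symplectic form on $\R^4$. If $n$ is odd, then $\beta_n(a,b)$ is a nonzero multiple of $|\mu|^{n-1}\langle\mu a,b\rangle$. For this form, at $\mu=\mathbf i$ and $(a,b,d)=(1,\mathbf i,\mathbf j)$, the sum in \eqref{jacobi} equals $(n+2)\mathbf k\neq0$. Hence $\beta=0$.

Lemma \ref{special}(2) now applies, and we pass to polar coordinates $z=r\hat z$. Since $H$ acts freely on the sphere, the Hamiltonian vector fields of $p$ and $\mu$ are pointwise independent, even at $r=0$. Equivalently, the submanifold $\{p=0,\mu=0\}$ is transverse to the leaves there. By Lemma \ref{extend}, $\tilde c$ is analytic in polar coordinates across $r=0$. So is every coefficient of $I(\tilde c)$.

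The ideal $\mc J$ has analytic generators of the form $p_i+O(\hbar)$ and $\mu_i+O(\hbar)$. Dividing by them repeatedly gives
\[
I(\tilde c)\cdot\mathbf 1=\sum_k\hbar^kf_k(q,z,y)\cdot\mathbf 1,
\]
where the $f_k$ are analytic in polar coordinates, and in particular bounded near $\ell_1$. The series $\sum\hbar^kf_k$ and $\sum\hbar^k\Gamma_k$ are related by a series of differential operators that are analytic at $\ell_1$, with leading term the identity. If $\Gamma_0,\dots,\Gamma_{k-1}$ are analytic at $\ell_1$, then so is $\Gamma_k-f_k$. Thus $\Gamma_k$ is bounded and has no pole. The lemma follows by induction.
\end{proof}

This completes the proof of Theorem \ref{finite}.

\section{Highest Weight Vectors}\label{Highest}

We return to an arbitrary pair. Let $h\in\g$ be an element such that $\ad h$ is diagonalizable with real eigenvalues. Decompose $\g=\g^-\oplus\cc\oplus\g^+$ according to their signs, and use the same superscripts for $h$-stable subspaces. Let $\ell\in\g^*$ vanish on $\g^\pm$. We write $\wU=\wU(\g)$ for the completion of $U_\hbar(\g)$ at the ideal generated by $\hbar$ and the elements $X-\ell(X)$. This is the algebra of Taylor series at $\ell$ of sections of $\mc U$. By Theorem \ref{Kont}(2), its center consists of the series in $\hbar$ whose coefficients are formal Casimir functions.

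If $a\in\wU$ commutes with $h$, there is a unique $\varphi_h(a)\in\wU(\cc)$ with
\[
a-\varphi_h(a)\in\wU\g^+,\qquad\text{or equivalently}\qquad a-\varphi_h(a)\in\g^-\wU.
\]
Thus $a$ acts on highest weight vectors through $\varphi_h(a)$. The map $\varphi_h$ is a homomorphism, and its top-order term is restriction to $\cc^*$. For a character $\eta$ of $\cc$, let $\tau_\eta$ be the automorphism $X\mapsto X+\hbar\eta(X)$ of $\wU(\cc)$. For a $\cc$-module $W$, let $\tr_W$ be its trace character. We set
\[
\psi_h=\tau_{-\frac12\tr_{\g^+}}\circ\varphi_h.
\]

The two lemmas below adapt standard homological arguments: the computation of the bottom layer in cohomological induction \cite{KV}, and the Casselman--Osborne lemma \cite{CO}. Both use the following fact. Let $\mf a$ be a subalgebra on which $\ell$ vanishes, and let $\chi$ be a character of $\mf a$. Then the Chevalley--Eilenberg complex $\wU\otimes\Lambda\mf a$, built on the generators $X-\hbar\chi(X)$, is a free resolution of the quotient of $\wU$ by the left ideal they generate. Indeed, modulo $\hbar$ it is the Koszul complex of part of a coordinate system.

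\begin{lemma}\label{descend}
Let $h\in\kk$ and $\ell\in\p^*$. Define a character of $\kk\cap\cc$ by
\[
\chi_h=\chi+\tr_{\kk^-}+\tfrac12\tr_{\g^+}.
\]
Suppose that $a\in\wU$ commutes with $\kk$ and annihilates the generator of the completed module $\widehat Q_\chi$. Then $\psi_h(a)$ annihilates the generator of the completed module $\widehat Q_{\chi_h}$ for $(\cc,\kk\cap\cc)$.
\end{lemma}

\begin{proof}
Let $V$ be the completed module for $(\cc,\kk\cap\cc)$ with character $\chi+\tr_{\kk^-}$, and let $v$ be its generator. We must show that $\varphi_h(a)v=0$. Put
\[
W=(\wU/\wU\g^+)\otimes_{\wU(\cc)}V.
\]
Right multiplication by $a$ is an endomorphism of the resolution $\wU\otimes\Lambda\kk$ that induces zero on $\widehat Q_\chi$. It is therefore null-homotopic, and $a$ acts by zero on the cohomology of the complex $\Lambda\kk^*\otimes W$.

Grade this complex by $\ad h$, placing $V$ in degree zero. The part of highest weight is the direct summand
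\[
\det(\kk^-)^*\otimes\Lambda(\kk\cap\cc)^*\otimes V.
\]
It begins in cohomological degree $\dim\kk^-$, so it has no nonzero coboundaries in that degree. Let $\omega$ span $\det(\kk^-)^*$. Our choice of character makes $\omega\otimes v$ a cocycle. Hence $a(\omega\otimes v)=\omega\otimes\varphi_h(a)v$ is a coboundary, and it must vanish.
\end{proof}

Every $\kk$-invariant element of $\widehat Q_\chi$ is represented by an element of $\wU$ that commutes with $\kk$, namely its representative in the coordinates of $\p$. So $\psi_h$ induces a map
\[
\Psi_h:\widehat Q_\chi^{\,\kk}\longrightarrow\widehat Q_{\chi_h}.
\]
Modulo $\hbar$ it is restriction to $\p^*\cap\cc^*$. It preserves polynomials and degrees, and it is an algebra homomorphism on $\D_{\hbar,\chi}$.

Now let $T\subset K$ be a torus that fixes $\ell$, and take $\cc=\g^T$. We call $h\in i\,\mathrm{Lie}\,T$ \emph{regular} if its centralizer in $\g$ is $\cc$.

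\begin{lemma}\label{chamber}
If $a$ is central in $\wU$, then $\psi_h(a)$ is central in $\wU(\cc)$, and it is the same for all regular $h$.
\end{lemma}

\begin{proof}
Centrality holds because $\psi_h$ is a homomorphism whose image is all of $\wU(\cc)$. We first show, for any grading element $h$ of any Lie algebra, that
\begin{equation}\label{opposite}
\varphi_{-h}(a)=\tau_{-\tr_{\g^+}}\varphi_h(a).
\end{equation}
The algebra $\wU(\cc)$ acts on the resolution $\wU\otimes\Lambda\g^+$ by the chain maps
\[
(b\otimes\omega)X=bX\otimes\omega-\hbar\,b\otimes(\ad X)\omega.
\]
The chain map $a-\varphi_h(a)$ induces zero on $\wU/\wU\g^+$, so it is null-homotopic. In top degree it is right multiplication by $a-\tau_{-\tr_{\g^+}}\varphi_h(a)$. Since $\g^+$ is nilpotent, the top differential sends the generator to a vector with entries in $\g^+$. The homotopy therefore shows that $a-\tau_{-\tr_{\g^+}}\varphi_h(a)\in\g^+\wU$, which is \eqref{opposite}.

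Using \eqref{opposite} for both $h$ and $-h$, we see that $\varphi_h(a)$ is fixed by $\tau_\eta$, where $\eta=\tr_{\g^+}+\tr_{\g^-}$. It is then fixed by the logarithm $\hbar\partial_\eta$ of $\tau_\eta$, and so by $\tau_{\eta/2}$. Together with \eqref{opposite}, this gives $\psi_{-h}(a)=\psi_h(a)$.

Finally, join two regular elements by a segment with direction $h_1$. At each of its finitely many nonregular points $h_0$, and for small $\epsilon>0$,
\[
\psi_{h_0\pm\epsilon h_1}=\psi_{\pm h_1}\circ\psi_{h_0},
\]
where $\psi_{\pm h_1}$ is formed in the centralizer of $h_0$. Since $\psi_{h_0}(a)$ is central there, the two signs give the same result.
\end{proof}

\section{The Isomorphism}\label{Iso}

Fix a principal point $\ell\in\p^*$, with stabilizer $M$. Let $T$ be a maximal torus of $M^0$, and put $\cc=\g^T$. The Killing form gives a decomposition into ideals $\cc=\mf t\oplus\cc'$. Consider the pair
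\[
(\cc',K'),\qquad K'=Z_K(T)/T,\qquad \kk'=\kk\cap\cc'.
\]
The annihilator of $\kk'$ in $\cc'^*$ is $(\p^*)^T$. The stabilizer of $\ell$ in $\kk'$ is $\m\cap\cc'=0$, so Section \ref{Finite} applies to this pair. Since $\mf t$ acts on $\widehat Q_{\chi_h}$ by scalars, we may regard this module as the corresponding module for $(\cc',\kk')$. All completions below are taken at $\ell$.

\begin{lemma}\label{restrict}
\begin{enumerate}
\item Restriction to $(\p^*)^T$ is injective on $\kk$-invariant formal series at $\ell$. It maps $\mc P$ onto the $N_K(T)$-invariant polynomials on $(\p^*)^T$.
\item Every formal Casimir function on $\cc'^*$ at $\ell$ is the restriction of a formal Casimir function on $\g^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Injectivity follows from $\p^*=\kk\ell+(\p^*)^T$. Let $f$ be an $N_K(T)$-invariant polynomial on $(\p^*)^T$. Maximal tori of $M^0$ are conjugate, so $N_K(M)\subset M^0N_K(T)$. Hence the restriction of $f$ to $(\p^*)^M$ is invariant under $N_K(M)$. By the Luna--Richardson theorem \cite{LR}, restriction maps $\mc P$ onto $\C[(\p^*)^M]^{N_K(M)}$, so some $F\in\mc P$ agrees with $f$ on $(\p^*)^M$. Since $(\p^*)^T=\kk^T\ell+(\p^*)^M$, invariance shows that $F=f$ near $\ell$ in $(\p^*)^T$, and therefore everywhere.

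(2) Put $\mf l=\m+\g^{\m}$. Let $\mf l'$ be the Killing complement of $\m$ in $\mf l$, and let $\mf q$ be the Killing complement of $\m\cap[\m,\g]$ in $[\m,\g]$. Then
\[
\g=\mf l\oplus\mf q,\qquad \mf l=\m\times\mf l',\qquad[\mf l,\mf q]\subset\mf q,\qquad \cc'=\mf l'\oplus\mf q^T.
\]
The point $\ell$ vanishes on $\m$ and $\mf q$. The quotient $\g_\ell/\m$ embeds in the annihilator of $\kk\ell$ in $\g/\kk$, on which $M$ acts trivially. Hence $\g_\ell\subset\mf l$, and the form $\ell([\cdot,\cdot])$ is nondegenerate on $\mf q$ and on $\mf q^T$. Thus $\mf l^*\subset\g^*$ and $\mf l'^*\subset\cc'^*$ are Poisson transversals at $\ell$. Because $[\mf l,\mf q]\subset\mf q$, they carry their linear Poisson structures.

Given a Casimir function on $\cc'^*$, restrict it to $\mf l'^*$, extend it to $\mf l^*$ so that it is constant along $\m^*$, and extend the result to $\g^*$ by Theorem \ref{split}. The restriction of this function to $\cc'^*$ is a Casimir function that agrees with the original one on $\mf l'^*$. So the two are equal.
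\end{proof}

Let $c\in Z(\mc P)$ be homogeneous. By Lemma \ref{criterion}, its restriction $c'$ to $(\p^*)^T$ is Poisson central for the pair $(\cc',K')$. For each regular $h$, Theorem \ref{finite} gives a polynomial central element
\[
\Gamma^h=\Gamma_{\chi_h}(c').
\]
Our goal is to lift it to $\D_{\hbar,\chi}$. We first do so formally at $\ell$.

\begin{lemma}\label{local}
For each Weyl chamber of $\m$ there is a central element $a\in\wU(\g)$ such that $\Psi_h(a\cdot\mathbf 1)=\Gamma^h$ for all regular $h$ in that chamber.
\end{lemma}

\begin{proof}
As a $T$-module, $\p$ is the sum of $\kk/\m$ and a trivial module. So on $\mf t$ we have $\tr_{\g^+}=2\tr_{\kk^+}-\tr_{\m^+}$, and therefore
\[
\chi_h|_{\mf t}=\chi-\tfrac12\tr_{\m^+}.
\]
This depends only on the chamber of $\m$ that contains $h$. Compose $\psi_h$ with the map $\wU(\cc)\to\wU(\cc')$ that sends $X\in\mf t$ to $\hbar\chi_h(X)$. We obtain a $\C[[\hbar]]$-linear map from the center of $\wU(\g)$ to the center of $\wU(\cc')$. By Lemma \ref{chamber}, it is the same for all regular $h$ in the chamber. By Lemma \ref{restrict}(2), it is surjective modulo $\hbar$, and hence surjective. Let $a$ be a preimage of the Taylor series of $I(\widetilde{c'})$.
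\end{proof}

\begin{lemma}\label{global}
There is a unique homogeneous $\gamma_\chi(c)\in\D_{\hbar,\chi}$ such that $\Psi_h(\gamma_\chi(c))=\Gamma^h$ for all regular $h$.
\end{lemma}

\begin{proof}
Each $\Psi_h$ is injective by Lemma \ref{restrict}(1), which gives uniqueness. Suppose that we have found $D\in\D_{\hbar,\chi}$, homogeneous of the same degree as $c$, with
\[
\Gamma^h-\Psi_h(D)=\hbar^kf_h+O(\hbar^{k+1})
\]
for all regular $h$. For $k=0$ we can take $D=0$. The $f_h$ are polynomials on $(\p^*)^T$. All our constructions are equivariant, so
\begin{equation}\label{equiv}
w\cdot f_h=f_{wh}\qquad(w\in N_K(T)).
\end{equation}

Fix a chamber of $\m$, and take $a$ from Lemma \ref{local}. The element $a\cdot\mathbf 1-D$ is $\kk$-invariant, and its image under $\Psi_h$ is divisible by $\hbar^k$. By Lemma \ref{restrict}(1),
\[
a\cdot\mathbf 1-D=\hbar^kf+O(\hbar^{k+1})
\]
for a $\kk$-invariant formal series $f$. For every regular $h$ in the chamber, the Taylor series of $f_h$ is the restriction of $f$. It follows that $f_h$ is constant as $h$ varies in the chamber. It also follows that $f_h$ is invariant under $N_{M^0}(T)$, because $M^0$ fixes $\ell$ and $f$. This group is transitive on the chambers of $\m$. So by \eqref{equiv}, $f_h$ does not depend on $h$ at all, and it is invariant under $N_K(T)$.

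By Lemma \ref{restrict}(1), $f_h$ is the restriction of a polynomial in $\mc P$ of degree $\deg c-k$. Add $\hbar^k$ times a homogeneous lift of this polynomial to $D$. The error is now $O(\hbar^{k+1})$. By homogeneity it vanishes once $k$ exceeds $\deg c$.
\end{proof}

We can now prove Theorem \ref{MainThm}. Fix a regular $h$. The map $\Psi_h$ is an injective homomorphism on $\D_{\hbar,\chi}$, and $\Gamma^h$ is central and depends multiplicatively on $c$. Hence $\gamma_\chi(c)$ is central, and $\gamma_\chi$ extends to a graded algebra homomorphism on $Z(\mc P)$, with $\gamma_\chi(c)\equiv c$ modulo $\hbar$. Setting $\hbar=1$ gives a homomorphism $Z(\mc P)\to Z(\D_\chi)$ under which a homogeneous $c$ goes to an operator with principal symbol $c$. It is injective. It is surjective by induction on the order, because the principal symbol of a central operator is Poisson central. This proves part (1) and the first isomorphism in part (2).

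For the second isomorphism, replace $\chi$ by $s\chi$. The parameter $s$ enters the modules and the maps $\Psi_h$ only through the product $\epsilon=s\hbar$. In the coordinates of $\p$, both $\Gamma^h$ and $\Psi_h$ are therefore polynomial in $(\hbar,\epsilon)$, and the leading term of $\Psi_h$ is the fixed injective restriction map. Solving $\Psi_h(\gamma_{s\chi}(c))=\Gamma^h$ order by order, we find that $\gamma_{s\chi}(c)$ is polynomial in $(\hbar,\epsilon)$ as well.

It thus defines an element of the algebra obtained by reducing $U_\hbar(\g)[\epsilon]$ at $X=\epsilon\chi(X)$, which is free over $\C[\hbar,\epsilon]$. Centrality and multiplicativity hold on every line $\epsilon=s\hbar$, so they hold identically. Specializing to $\hbar=0$ and $\epsilon=1$ gives a homomorphism $Z(\mc P)\to Z(\mc P_\chi)$ under which a homogeneous $c$ goes to a function with top-degree term $c$. The top-degree term of any element of $Z(\mc P_\chi)$ lies in $Z(\mc P)$, so this homomorphism is bijective. The proof of Theorem \ref{MainThm} is complete.

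\section{Example}\label{Example}

We illustrate the two cases of Section \ref{Finite} with $K=\SU_2$.

First let $G=K\ltimes N$, where $N$ is the five-dimensional Heisenberg group. This is a nilpotent Gelfand pair. Choose a basis of $\mf n$ with $[\xi_i,x_j]=\delta_{ij}Z$ for $i,j=1,2$, and put
\[
u=x_1\xi_1+x_2\xi_2\in\C[\mf n^*],\qquad \hat u=x_1\xi_1+x_2\xi_2+Z\in U(\mf n).
\]
Then $\mc P=\C[u,Z]$. Let $\mu$ be the $\kk^*$-coordinate on $\g^*$, and let $\mu_\HH$ be the quadratic moment map in $(x,\xi)$. The polynomial $C(Z\mu-\mu_\HH)$ is $\g$-invariant and restricts to $u^2$. Hence $\tilde u$ is a square root of it, and $\tilde u$ is singular along $u=0$. This is the situation of Lemma \ref{caseA}.

Our construction commutes with the dilations of $N$, so $\gamma(u)=\hat u+bZ$ for some constant $b$. The Duflo map commutes with the anti-automorphism $X\mapsto-X$, which fixes $\hat u$ and negates $Z$. Applied to the even polynomial $C(Z\mu-\mu_\HH)$, this shows that $\gamma(u)^2$ is fixed, so $b=0$. In the Fock representation with $Z=\zeta$, the operator $\gamma(F(u,Z))$ therefore acts on polynomials of degree $m$ by
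\[
F\big(\zeta(m+1),\zeta\big).
\]
The spherical point used in \cite{FGJ} has $u=\zeta m$, and it gives the top-order term of this eigenvalue. Shifting $m$ by one makes the formula exact for all $F$ at once.

Next let $G=(\SU_2\times\SU_2)\ltimes\HH$, where the two factors act by left and right multiplication, and let $K$ be the first factor. Write the points of $\g^*$ as $(\mu,\sigma,z)$ with $\mu,\sigma\in\operatorname{Im}\HH$. The Poisson center of $\mc P$ contains $c=|\sigma|^2$, and its Casimir extension is
\[
\tilde c=|\sigma+z^{-1}\mu z|^2.
\]
This function has a pole along the complex hypersurface $|z|^2=0$, so Duflo's theorem for $\g$ does not apply to it. It is nevertheless analytic in polar coordinates, which is the situation of Lemma \ref{caseB}.

\end{document}
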